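\documentclass{amsart}
\usepackage{amssymb}
\usepackage[english]{babel}

\newcommand{\Ps}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\str}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ra}{\rightarrow}
\renewcommand{\phi}{\varphi}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ob}{ob}

\begin{document}
\title{Higher Noether-Lefschetz loci of surfaces in $\Ps^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
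We study the locus of smooth surfaces of degree $d$ in $\Ps^3$ with Picard number at least $r$. Its dimension is $\frac16(d-r/d)^3+O(d^2)$ for $r$ up to a fixed multiple of $d^2$, and at most $20d^5/r$ for every $r$.
\end{abstract}

\maketitle

\section{Introduction}
Let $U_d\subset \C[x,y,z,w]_d$ be the set of forms $F$ of degree $d\geq 4$ that define a smooth surface $S_F\subset\Ps^3$. The dimension of $U_d$ is about $d^3/6$. The Picard number $\rho(S_F)$ is at most $h^{1,1}$, which is about $2d^3/3$. The \emph{higher Noether-Lefschetz loci} are the sets
\[ \NL_r:=\{F\in U_d \mid \rho(S_F)\geq r\}.\]
Each is a countable union of closed subvarieties of $U_d$, and $\dim\NL_r$ denotes the largest dimension of such a subvariety.

For non-isotrivial elliptic surfaces Kloosterman \cite{Klo} determined the dimension of the analogous loci for all $r$. He observes in \cite[Section 9]{Klo} that the same infinitesimal method does not seem to reach larger Picard numbers in $\Ps^3$. In this paper we treat surfaces in $\Ps^3$, with $r$ allowed to grow with $d$.

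Write $t_+=\max(t,0)$ and set
\begin{equation}\label{defc}
c(d,r):=\sum_{\substack{a\geq 0,\;0\leq b<d\\ ad+b<r}} (d+1-a-b)_+ .
\end{equation}
All implied constants in this paper are absolute.

\begin{Thm}\label{MainSmall} Suppose $2\leq r\leq 10^{-7}d^2$. Then
\[ \dim\NL_r=\frac16\Big(d-\frac rd\Big)^3+O(d^2).\]
More precisely, $\codim\NL_r=c(d,r)+O(r^{2/9}d^{14/9})$.
\end{Thm}

In this range $c(d,r)$ has order $rd$, so the second formula is asymptotic as soon as $r/d^{5/7}\ra\infty$. Up to the error term, the dimension is attained by surfaces containing part of a grid of lines. Conversely, if $r/d$ is large then a general surface in any component of maximal dimension contains nearly $r$ lines (Proposition~\ref{lines}).

Our second result has no restriction on $r$.

\begin{Thm}\label{MainLarge} For all $d\geq 4$ and $r\geq 1$ we have
\[ \dim\NL_r\leq \frac{20\,d^5}{r}.\]
\end{Thm}

Thus a family with a positive proportion of all moduli has Picard number $O(d^2)$, which is smaller than the Hodge bound by a factor of order $d$. Together the two theorems identify the scale at which the loci $\NL_r$ collapse.

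\begin{Cor}\label{threshold} Let $d\ra\infty$ and let $r$ depend on $d$. The ratio $\dim\NL_r/\dim U_d$ tends to $1$ if and only if $r/d^2\ra0$. It tends to $0$ if $r/d^2\ra\infty$ and $\NL_r\neq\emptyset$.
\end{Cor}

Kloosterman asks in \cite[Section 9]{Klo} for the inequality $\codim\NL_r\geq r-\rho_{\rm gen}$ on other moduli spaces of surfaces, where $\rho_{\rm gen}$ is the generic Picard number. On $U_d$ we obtain it for $r$ up to within $O(d^2)$ of $\dim U_d$.

\begin{Cor}\label{KloCor} If $d$ is sufficiently large and $r\leq d^3/6-121d^2$, then $\codim\NL_r\geq r-1$.
\end{Cor}

The published results on $\dim \NL_r$ that we know of concern small $r$. Green \cite{Green} and Voisin \cite{Voi} proved that $\codim\NL_2=d-3$ and that, for $d\geq5$, only the surfaces containing a line attain this value. Griffiths and Harris \cite[p.~208]{GH} conjectured that for $3\leq r\leq d$ the codimension of $\NL_r$ is $(r-1)(d-3)-\binom{r-3}{2}$, the value given by $r-1$ coplanar lines. This number equals $c(d,r-1)-2r-1$. Otwinowska \cite{Otw} described the components of $\NL_2$ of codimension at most $bd$ when $d\gg b$, and Dan \cite{Dan} treated the Griffiths-Harris conjecture when $d\gg r$. Our results are not exact enough to decide that conjecture. Their subject is the range beyond it.

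The proof of Theorem~\ref{MainSmall} uses periods. If a family has codimension at most a small multiple of $d^3$, then its tangent space generates an ideal that contains, in high degree, all multiples of a form $g$ of low degree. By differentiating the period equations three times we show that the Picard classes of the family are supported on $g=0$. A surface in the family therefore contains a curve with at least $r$ components, and we count the conditions this imposes. The use of higher derivatives of the period equations goes back to Otwinowska \cite{Otw} and Maclean \cite{Mac}.

The proof of Theorem~\ref{MainLarge} is independent of this, and is a form of bend and break. We deform a surface while fixing many of its plane sections \emph{together with the line bundles on them}. Such a deformation has to go to infinity. At one of the planes a rational family of plane curves of small degree then breaks off. This family inherits all the line bundles, so its Mordell-Weil rank bounds $r$. Fixing many points in order to break off a curve of small degree is the idea of Miyaoka and Mori \cite{MM}; see also \cite{JLR}. The point that makes it work here is that fixing the line bundles on one plane section costs $O(d^2)$ conditions, however many line bundles there are.

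The paper is organized as follows. Section~\ref{Prel} fixes notation and proves a growth estimate that is used in both proofs. In Section~\ref{under} we construct large families with high Picard number. In Section~\ref{curves} we count the surfaces containing a reduced curve. In Section~\ref{support} we study families of small codimension, and in Section~\ref{upperA} we prove Theorem~\ref{MainSmall}. Section~\ref{upperB} contains the proofs of Theorem~\ref{MainLarge} and the corollaries. In Section~\ref{concl} we discuss what remains open.

\section{Definitions \& Notation}\label{Prel}
We work over $\C$. Let $A=\C[x,y,z,w]$ and $a_m=\dim A_m=\binom{m+3}{3}$. For a smooth surface $S\subset\Ps^3$ we regard $\Pic(S)$ as a subgroup of $H^2(S,\Z)$.

\begin{Def} A \emph{family of rank $r$} is a smooth irreducible variety $Z$, with an unramified morphism $Z\ra U_d$ and line bundles $\cL_1,\dots,\cL_r$ on the induced family of surfaces that are linearly independent in the Picard group of each fiber. Its \emph{codimension} is $a_d-\dim Z$. We identify each tangent space of $Z$ with a subspace of $A_d$.
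\end{Def}

The dimension of $\NL_r$ is the largest dimension of a family of rank $r$. Indeed, the relative Picard scheme has countably many components, so the geometric generic surface over an irreducible subvariety of $\NL_r$ carries $r$ independent line bundles. These spread out over a variety that is \'etale over the smooth locus of the subvariety.

We record some properties of the numbers (\ref{defc}). We have
\begin{equation}\label{cbasic} 0\leq c(d,r+1)-c(d,r)\leq d+1, \qquad c(d,r)\geq rd/4 \;\mbox{ if } r\leq d^2/4.\end{equation}
For $1\leq k\leq d$ one finds $c(d,kd)=a_d-a_{d-k}-1$. Hence
\begin{equation}\label{casym} a_d-c(d,r)=\frac16\Big(d-\frac rd\Big)^3+O(d^2)\qquad (0\leq r\leq d^2).\end{equation}

\begin{Def} Let $W\subset A_N^\vee$ be a space of linear functionals and let $0\leq j\leq N$. We denote by $W_j\subset A_{N-j}^\vee$ the span of the functionals $Q\mapsto\psi(PQ)$ with $\psi\in W$ and $P\in A_j$.
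\end{Def}

The following is a weak form of Macaulay's growth theorem.

\begin{Lem}\label{growth} The ratio $\dim W_j/a_j$ is a non-increasing function of $j$.\end{Lem}

\begin{proof} The module $\bigoplus_jW_j$ is a quotient of a free $A$-module generated in degree $0$. Passing to an initial submodule reduces the statement to the case of $A$ modulo a monomial ideal. Let $M_j$ be the set of exponent vectors of the monomials of degree $j$ outside that ideal. The divisors of such a monomial are also outside the ideal, so
\[ (j+1)\#M_{j+1}=\sum_{\mu\in M_{j+1}}\sum_{i=1}^4\mu_i\leq\sum_{\nu\in M_j}\sum_{i=1}^4(\nu_i+1)=(j+4)\#M_j.\]
Since $a_{j+1}/a_j=(j+4)/(j+1)$, the lemma follows.
\end{proof}

\section{The lower bound}\label{under}
In this section we construct the families that account for the main term in Theorem~\ref{MainSmall}.

\begin{Prop}\label{grid} Let $1\leq r\leq(d-1)^2$ and $k=\lceil r/(d-1)\rceil$. Then
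\[ \codim\NL_r\leq c(d,r+k)= c(d,r)+O(r+d).\]
\end{Prop}

\begin{proof} Take general linear forms $l_0,\dots,l_{k-1}$ and $m_0,\dots,m_{d-1}$. Let $l$ and $m$ be their respective products, and let $L_{ab}$ be the line $l_a=m_b=0$. For general $G\in A_{d-k}$ the surface $lG+m=0$ is smooth. Away from the lines this is Bertini's theorem. Along the lines the differential is $G\,dl+dm$. This does not vanish, because the planes cross normally and $G$ is nonzero at their triple points.

On this surface $L_{ab}^2=2-d$, and two distinct lines meet exactly when they share an index. The intersection matrix is therefore $J_k\otimes I+I\otimes J_d-dI$, where $J_n$ is the $n\times n$ matrix of ones. As $0<k<d$, its kernel has dimension $k-1$.

Note that $r+k\leq kd$. Let $B$ be the union of the $r+k$ lines $L_{ab}$ with $ad+b<r+k$. Their classes span a group of rank at least $r$. The same holds on every smooth surface of degree $d$ containing $B$, since these surfaces form a connected family.

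Order the lines by $ad+b$. Then $L_{ab}$ meets the preceding lines in $a+b$ distinct points, so it imposes at most $(d+1-a-b)_+$ new conditions on $A_d$. Hence $B$ imposes at most $c(d,r+k)$ conditions. The final estimate follows from (\ref{cbasic}).
\end{proof}

\section{Surfaces containing a reduced curve}\label{curves}
We show that no reduced curve on a smooth surface imposes fewer conditions than a grid. The argument is the one behind Noether's theorem on linear systems on plane curves (see \cite{Har}), and uses the numerical character of Gruson and Peskine \cite{GP}.

\begin{Lem}\label{hilb} Let $B$ be a reduced curve of degree $\delta$ on a smooth surface $S$ of degree $d$. Then $B$ imposes at least $c(d,\delta)$ conditions on $A_d$.\end{Lem}

\begin{proof} Let $\Gamma\subset C$ be the intersection of $B\subset S$ with a general plane. The Hilbert functions satisfy $h_B(m)-h_B(m-1)\geq h_\Gamma(m)$. Hence $h_B(d)\geq\sum_{m=0}^dh_\Gamma(m)$.

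In general coordinates $y,z,w$ on the plane, the coordinate ring $R$ of $C$ is free over $P=\C[y,z]$, with basis $1,w,\dots,w^{d-1}$. Let $I\subset R$ be the ideal of $\Gamma$. Since $R/I$ has depth one, $I$ is a free $P$-module of rank $d$. Let $n_0\leq\dots\leq n_{d-1}$ be the degrees of a basis. Comparing Hilbert polynomials gives $\sum_b(n_b-b)=\delta$.

If $n_{b+1}\geq n_b+2$, then the $P$-span of the first $b+1$ basis elements is stable under $w$. It is then a nonzero ideal of the domain $R$ of rank less than $d$, which is impossible. So the sequence $n_b-b$ is non-increasing.

Put $\omega(n)=\sum_{m=0}^d(m-n+1)_+$. This function is convex, and $\omega(n)-\omega(n+1)=(d+1-n)_+$ for $n\geq0$. We have
\[ \sum_{m=0}^dh_\Gamma(m)=\sum_b\big(\omega(b)-\omega(n_b)\big),\qquad c(d,\delta)=\sum_b\big(\omega(b)-\omega(n'_b)\big),\]
where $n'_b=b+\#\{a\geq 0\mid ad+b<\delta\}$. The sequence $n'_b-b$ is non-increasing, has sum $\delta$, and its terms differ by at most one. Therefore $\sum_{b\geq j}n_b\leq\sum_{b\geq j}n'_b$ for all $j$, with equality for $j=0$. Both $(n_b)$ and $(n'_b)$ are non-decreasing, so $(n'_b)$ majorizes $(n_b)$. By convexity $\sum\omega(n_b)\leq\sum\omega(n'_b)$.
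\end{proof}

\begin{Cor}\label{count} Fix positive integers $\delta_1,\dots,\delta_t$. The set of $F\in U_d$ such that $S_F$ contains distinct irreducible curves of degrees $\delta_1,\dots,\delta_t$ is constructible, of codimension at least
\[ c\Big(d,\sum\delta_j\Big)-10\sum\delta_j^2.\]
\end{Cor}

\begin{proof} An irreducible curve of degree $\delta$ is a component of the intersection of two cones of degree $\delta$ without common component. These curves therefore form a subset of the Chow variety of dimension at most $2\binom{\delta+2}{2}+4\leq10\delta^2$. Now apply Lemma~\ref{hilb} to the fibers of the incidence variety.
\end{proof}

\section{Families of small codimension}\label{support}
In this section we prove the following statement, which supplies the curves needed in Corollary~\ref{count}.

\begin{Prop}\label{supp} Let $Z$ be a family of rank $r$ and codimension $c$, and let $S=S_F$ be any of its fibers. Let $k\geq1$ be an integer with
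\[ a_k>125c\qquad\mbox{and}\qquad d\geq12k+25.\]
Then there is a nonzero $g\in A_k$ such that each class $c_1(\cL_i|_S)$ is a rational combination of the irreducible components of $S\cap\{g=0\}$. In particular, this curve has at least $r$ components.
\end{Prop}

For the rest of the section we keep these hypotheses. Let $T\subset A_d$ be the tangent space of $Z$ at the given point; it has codimension $c$. Put $u=\lceil d/4\rceil$ and $N=d+u$. A product of subspaces of $A$ denotes the span of the products of their elements.

\begin{Lem}\label{findg} There is a nonzero $g\in A_k$ such that
\[ g^nA_{m-nk}\subset T^nA_{m-nd}\qquad\mbox{whenever } n\geq1 \mbox{ and } m\geq nN.\]
\end{Lem}

\begin{proof} Let $W\subset A_N^\vee$ be the annihilator of $TA_u$. Then $W_u$ annihilates $T$, so $\dim W_u\leq c$. By Lemma~\ref{growth},
\[ \dim W_{N-k}\leq c\,a_{N-k}/a_u\leq c\,(N/u)^3\leq125c<a_k.\]
Hence $W_{N-k}$ annihilates some nonzero $g\in A_k$. This means that $gA_{N-k}\subset TA_u$. Take the $n$-th power of this inclusion and multiply by $A_{m-nN}$.
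\end{proof}

Fix such a $g$, and let $\lambda$ be one of the classes $c_1(\cL_i|_S)$.

\begin{Lem}\label{linear} For every $G\in A_{d-2k}$ close to $0$, the parallel transport of $\lambda$ to the surface $F+g^2G=0$ is of type $(1,1)$.\end{Lem}

\begin{proof} We use Griffiths' description of periods \cite{Grif}. Let $\Omega$ be the generator of $H^0(\Omega^3_{\Ps^3}(4))$, and let $\tau\subset\Ps^3\setminus S$ be the tube over a cycle dual to $\lambda$. For $F'$ close to $F$, the class $\lambda$ is of type $(1,1)$ on $S_{F'}$ if and only if
\begin{equation}\label{period} \int_\tau\frac{P\,\Omega}{F'}=0\qquad\mbox{for all } P\in A_{d-4}.\end{equation}
Define functionals $\phi_n$ on $A_{(n+1)d-4}$ by $\phi_n(Q)=\int_\tau Q\,\Omega/F^{n+1}$. Then $\phi_0=0$, and the integral in (\ref{period}) equals $\sum_n(-1)^n\phi_n\big((F'-F)^nP\big)$. So it suffices to prove that $\phi_n$ vanishes on all multiples of $g^{2n}$, for every $n\geq1$.

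Let $\xi\in T$. Since $Z$ is smooth, it contains an arc with expansion $F+t\xi+t^2\eta+t^3\zeta+\cdots$. Equation (\ref{period}) holds along this arc. Its coefficients of $t$, $t^2$ and $t^3$ give, for all $P\in A_{d-4}$,
\begin{align*}
\phi_1(\xi P)&=0,\\
\phi_2(\xi^2P)&=\phi_1(\eta P),\\
\phi_3(\xi^3P)&=2\phi_2(\xi\eta P)-\phi_1(\zeta P).
\end{align*}
The powers $\xi^n$ span $T^n$. Moreover $d\geq12k+25$ gives $d-4-3k\geq3u$, and hence
\[ 2d-4\geq N,\qquad 3d-4-k\geq2N,\qquad 4d-4-3k\geq3N.\]
We may therefore apply Lemma~\ref{findg} three times.
\begin{itemize}
\item By the first equation $\phi_1$ vanishes on $TA_{d-4}$, and so on all multiples of $g$.
\item By the second equation $\phi_2$ then vanishes on $gT^2A_{d-4-k}$, and so on all multiples of $g^3$.
\item By the third equation $\phi_3$ then vanishes on $g^3T^3A_{d-4-3k}$, and so on all multiples of $g^6$.
\end{itemize}
This proves the claim for $n\leq3$.

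For $n\geq4$ we use induction. Suppose $g^{2n}Q$ has degree $(n+1)d-4$. Then $\deg Q\geq5d-4-8k>4d-8$. The Jacobi ring of $F$ vanishes in degrees above $4d-8$, so we can write $Q=\sum_iQ_i\,\partial_iF$. Reduction of the pole order gives
\[ \phi_n(g^{2n}Q)=\frac1n\,\phi_{n-1}\Big(\sum_i\partial_i(g^{2n}Q_i)\Big).\]
The argument on the right is divisible by $g^{2n-2}$, so this is zero.
\end{proof}

It remains to prove a Noether-Lefschetz theorem with base locus, in the manner of \cite{Lop}. Because $g$ occurs squared, the classical monodromy argument applies whatever the singularities of $g=0$ are.

\begin{proof}[Proof of Proposition~\ref{supp}] Put $m=d-2k$, and let $v$ be the fiber coordinate on the total space of $\str_{\Ps^3}(m)$. Let $Y$ be the threefold $F+g^2v=0$ in this space. It is smooth: where $g\neq0$ the derivative with respect to $v$ is nonzero, and where $g=0$ the differential of the equation is $dF$. The open set $g\neq0$ is dense in $Y$ and isomorphic to $\Ps^3\setminus\{g=0\}$, whose Picard group is finite. Hence $Y$ is rational, and $\Pic(Y)\otimes\Q$ is spanned by the components of $Y\cap\{g=0\}$.

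The sections $v$ and $A_m$ embed $Y$ as a locally closed subvariety of a projective space. The hyperplane section $v=G$ is the surface $F+g^2G=0$. The total space $\mathcal S\subset Y\times A_m$ of these sections is a bundle of affine spaces over $Y$. So $\mathcal S$ is smooth and rational, and $\Pic(\mathcal S)=\Pic(Y)$. The second cohomology of a smooth compactification of $\mathcal S$ is therefore spanned by divisors. By the global invariant cycle theorem \cite[4.1.1]{DelH}, every class in $H^2(S,\Q)$ that is invariant under the monodromy of $\mathcal S\ra A_m$ is a combination of the components of $S\cap\{g=0\}$. We have to show that $\lambda$ is invariant.

The set $\Delta\subset A_m$ of singular sections is irreducible or empty, being the image of an open subset of the conormal variety of $Y$. If it is not a hypersurface, the monodromy is trivial. If it is a hypersurface, then by biduality its general point corresponds to a surface with a single node. The monodromy group is then generated by the reflections in the vanishing cycles, and these cycles are conjugate up to sign.

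By Lemma~\ref{linear} and analytic continuation, all monodromy translates of $\lambda$ are of type $(1,1)$. Suppose that $\lambda\cdot\delta\neq0$ for some vanishing cycle $\delta$. Then $\delta$ is a multiple of the difference of two translates of $\lambda$. Hence all vanishing cycles are of type $(1,1)$, and so $H^{2,0}(S)$ is fixed by the monodromy. This is impossible, since $H^{2,0}(S)\neq0$ and the invariant classes are combinations of curves. Therefore $\lambda$ is invariant.
\end{proof}

\section{Upper bound for small Picard number}\label{upperA}

\begin{proof}[Proof of Theorem~\ref{MainSmall}] Let $Z$ be a family of rank $r$ of maximal dimension, and let $c$ be its codimension. Proposition~\ref{grid} gives
\[ c\leq c(d,r)+O(r+d)\qquad\mbox{and}\qquad c\leq 2r(d+1)\leq3rd.\]
Put
\[ k=\lfloor14(rd)^{1/3}\rfloor,\qquad E=(kd^2)^{2/3}=O(r^{2/9}d^{14/9}).\]
Then $a_k\geq(k+1)^3/6>125c$. The assumption $2\leq r\leq10^{-7}d^2$ gives $12k<4d/5$ and $d>1000$, so $d\geq12k+25$. Thus Proposition~\ref{supp} applies. Every surface in $Z$ contains distinct irreducible curves $B_1,\dots,B_r$ whose degrees satisfy
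\begin{equation}\label{degrees} \delta_1\leq\dots\leq\delta_r,\qquad \delta_1+\dots+\delta_r\leq kd.\end{equation}
In particular $r\leq kd\leq E$, so $r+d=O(E)$.

Curves of large degree may have many parameters, so we keep only some of the $B_j$. Let $t\leq r$ be minimal with $\delta_1+\dots+\delta_t\geq r$. Then
\[ \sum_{j<t}(\delta_j-1)\leq r-t\qquad\mbox{and}\qquad\delta_t(r-t+1)\leq kd.\]
It follows that
\[ \sum_{j<t}\delta_j^2\leq(\delta_t+1)(r-t)+t-1\leq kd+r\leq2E.\]
If $\delta_t^2\leq E$, we keep $B_1,\dots,B_t$. Otherwise we keep $B_1,\dots,B_{t-1}$, whose total degree is at least $t-1\geq r-kd/\delta_t\geq r-E/d$. In both cases the curves we keep have total degree at least $r-E/d$, and the squares of their degrees add up to at most $3E$.

There are finitely many possible sequences of degrees. Corollary~\ref{count} and (\ref{cbasic}) therefore give
\[ c\geq c(d,r)-(d+1)E/d-30E\geq c(d,r)-32E.\]
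This proves the second formula of the theorem. Since $E\leq d^2$, the first follows from (\ref{casym}).
\end{proof}

The same count describes the largest families.

\begin{Prop}\label{lines} For every $\theta\in(0,1/4)$ there is a constant $C(\theta)$ with the following property. If $C(\theta)d\leq r\leq10^{-7}d^2$, then every surface in a family of rank $r$ of maximal dimension contains at least $(1-4\theta)r$ lines.\end{Prop}

\begin{proof} Suppose that some surface in the family has fewer lines. Distinct lines on a smooth surface of degree $d\geq4$ have distinct classes, so they stay distinct under specialization. Hence the general surface in the family has fewer lines as well.

For such a surface take curves as in (\ref{degrees}), and put $t=\lfloor(1-\theta)r\rfloor$. Then $\delta_t\leq kd/(\theta r)$. If $C(\theta)$ is large, we also have
\[ \delta_1+\dots+\delta_t\geq2t-(1-4\theta)r\geq(1+\theta)r.\]
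Keep the shortest initial segment of total degree at least $(1+\theta)r$. The squares of its degrees add up to at most $\delta_t(2r+\delta_t)\leq3d^2/\theta^2$. By Corollary~\ref{count} and (\ref{casym}), the family has codimension at least $c(d,r)+\theta rd/4-O(d^2/\theta^2)$. For large $C(\theta)$ this contradicts Proposition~\ref{grid}.
\end{proof}

\section{Upper bound for large Picard number}\label{upperB}
Let $Z$ be a family of rank $r$. For a plane $H$, let $P_H$ be the scheme parametrizing a form of degree $d$ on $H$ that defines a smooth curve, together with $r$ points of the Picard scheme of that curve. On the open subset of $Z$ where $S_F\cap H$ is smooth we have a morphism
\[ \pi_H: F\mapsto\big(F|_H,\;\cL_1|_{S_F\cap H},\dots,\cL_r|_{S_F\cap H}\big)\in P_H.\]
The dimension of $P_H$ grows linearly with $r$. The next proposition shows that the dimension of the image does not.

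\begin{Prop}\label{image} The image of $\pi_H$ has dimension at most
\[ N_d:=\frac{d(d+1)(d+2)}{d-3}.\]
\end{Prop}

\begin{proof} We bound the rank of the differential of $\pi_H$ at an arbitrary point. Let $S=S_F$ be the corresponding surface, $L_i=\cL_i|_S$, and $T\subset A_d$ the tangent space. Let $H=\{x=0\}$ and $C=S\cap H$.

The normal bundle sequence of $S$ gives maps $\kappa:A_m\ra H^1(S,T_S(m-d))$. Define
\[ \ob_i:A_m\ra H^2(S,\str_S(m-d)),\qquad\ob_i(G)=\kappa(G)\cup c_1(L_i).\]
These maps commute with multiplication by forms. In degree $2d-4$ they take values in $H^2(K_S)=\C$, and so they span a subspace $W\subset A_{2d-4}^\vee$. By Serre duality, the common kernel $I_m\subset A_m$ of the $\ob_i$ is the annihilator of $W_{2d-4-m}$.

For $\xi\in A_d$, the class $\ob_i(\xi)$ is the obstruction to extending $L_i$ to the first order deformation $F+\epsilon\xi=0$. Hence $T\subset I_d$.

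Suppose that $\xi=xG\in T$ with $G\in I_{d-1}$. The deformation then has local trivializations that are the identity on $C$, and its gluing cocycle represents $\kappa(G)\in H^1(T_S(-C))$. Lift the transition functions of $L_i$ using these trivializations. Their failure to form a cocycle is a $2$-cocycle with values in $\str_S(-C)$, whose class is $\ob_i(G)=0$. So we can correct the lifts without changing them on $C$. This gives an extension of $L_i$ whose restriction to $C\times\Spec\C[\epsilon]$ is constant. Since $H^1(\str_S)=0$, it is the only extension. Thus $\xi$ is in the kernel of the differential of $\pi_H$.

As $xI_{d-1}\subset I_d$, the rank of the differential is at most
\[ \dim I_d-\dim I_{d-1}=\binom{d+2}{2}+\dim W_{d-3}-\dim W_{d-4}.\]
Lemma~\ref{growth} gives
\[ \dim W_{d-3}-\dim W_{d-4}\leq\frac{3}{d-3}\dim W_{d-4}\leq\frac{3a_d}{d-3}.\]
Adding $\binom{d+2}{2}$ yields $N_d$.
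\end{proof}

Next we choose the planes.

\begin{Lem}\label{flag} Let $S=S_F$ be smooth of degree $d\geq4$, and let $\ell\subset H$ be a very general pair of a line and a plane. Put $C=S\cap H$, and let $y$ be an equation of $\ell$ in $H$. Then $C$ is smooth, and:
\begin{enumerate}
\item the restriction $\Pic(S)\ra\Pic(C)$ is injective;
\item the Jacobian of $C$ is simple;
\item the tangent space at $F|_H$ to its $\GL_3$-orbit contains no nonzero multiple of $y^3$.
\end{enumerate}
\end{Lem}

\begin{proof} The first two statements are classical. For (1), note that the members of a Lefschetz pencil of plane sections are irreducible. If a line bundle is trivial on the generic member, then its pull-back to the blow-up of the base points is a multiple of a fiber. It has degree zero on the exceptional curves, so it is trivial. Since $\Pic(S)$ is countable, (1) follows.

For (2), we have $H^1(S,\Q)=0$, so the monodromy group of the plane sections is Zariski dense in the symplectic group of $H^1(C,\Q)$ by \cite[4.4.1]{DelW}. Hence all its subgroups of finite index act irreducibly.

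For (3), fix $H$ and let $V$ be the tangent space, so that $\dim V\leq9$. Let $n$ be maximal such that the $n$-th power of a general linear form divides a nonzero element of $V$. Near a general linear form $y$ we can find a holomorphic family
\[ \Phi(\alpha,\beta)=(y+\alpha z+\beta w)^nq(\alpha,\beta)\in V\]
with $q(0,0)$ not divisible by $y$. For $a+b\leq n$, the derivative $\partial_\alpha^a\partial_\beta^b\Phi(0,0)$ is congruent modulo $y^{n-a-b+1}$ to a nonzero constant times $y^{n-a-b}z^aw^bq(0,0)$. These derivatives are linearly independent elements of $V$. If $n\geq3$, there are at least ten of them. So $n\leq2$.
\end{proof}

We also need a bound for Mordell-Weil ranks. Let $J$ be an abelian variety of dimension $\gamma$ over $\C(u)$ with trivial constant part. The Ogg-Shafarevich inequality (see \cite{Ray}) states that
\[ \rank J(\C(u))\leq\sum_{p\in\Ps^1}\epsilon_p-4\gamma,\]
where $\epsilon_p$ is the codimension of the invariants of the local monodromy at $p$ on $H^1$.

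\begin{Lem}\label{MW} Let $f(u;y,z,w)$ be homogeneous of degree $d$ in $y,z,w$ and of degree $e$ in $u$. Suppose that $f=0$ is a smooth curve over $\C(u)$ whose Jacobian has trivial constant part. Then the Picard group of this curve has rank less than $3e(d-1)^2$.\end{Lem}

\begin{proof} The polynomial $f$ defines a map of degree at most $e$ from $\Ps^1$ to the space of plane curves. The discriminant hypersurface has degree $3(d-1)^2$. Suppose the map meets it with multiplicity $n_p$ at $p$. A small perturbation shows that the monodromy at $p$ is a product of $n_p$ transvections, so $\epsilon_p\leq n_p$. The Picard group therefore has rank at most $1+3e(d-1)^2-4\gamma$, where $\gamma\geq3$ is the genus.
\end{proof}

We can now break the family.

\begin{Prop}\label{break} Let $i\geq3$ be an integer. If $\dim Z>iN_d$, then
\[ r<\frac{3d(d-1)^2}{i}.\]
\end{Prop}

\begin{proof} Fix a point of $Z$, with surface $S=S_F$ and line bundles $L_1,\dots,L_r$. Choose a very general line $\ell$ and very general planes $H_1,\dots,H_i$ through it. Then Lemma~\ref{flag} applies to each pair $\ell\subset H_j$. Choose coordinates such that $\ell=\{x=y=0\}$ and $H_j=\{x=t_jy\}$.

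\emph{Step 1: a degeneration.} By Proposition~\ref{image}, the fiber of $(\pi_{H_1},\dots,\pi_{H_i})$ through our point contains a curve. The equation of the surface is a non-constant map from this curve to the affine space $A_d$. So it has a pole at some point of the smooth completion of the curve.

Let $K$ be an algebraic closure of the local field $\C((s))$ at that point, with its absolute value. We obtain a form $F_K$ over $K$ and $r$ line bundles on the surface $F_K=0$. Some coefficient of $F_K$ has absolute value greater than $1$. On each $H_j$, the form $F_K$ and the line bundles restrict to $F|_{H_j}$ and to the restrictions of $L_1,\dots,L_r$. In particular
\[ F_K=F+G\cdot\prod_{j=1}^i(x-t_jy)\]
for a form $G$ over $K$. Substituting $x=ty$ gives
\[ F_K(ty,y,z,w)=F(ty,y,z,w)+y^ip(t;y,z,w).\]
Here $p$ has degree at most $d$ in $t$ and vanishes at $t=t_1,\dots,t_i$. Its Gauss norm, the largest absolute value of a coefficient, is greater than $1$.

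\emph{Step 2: a limit of small degree.} The polynomial $p(t_j+u)$ has Gauss norm greater than $1$ and no constant term in $u$. So there is an $\alpha_j\in K$ with $0<|\alpha_j|<1$ such that $p(t_j+\alpha_ju)$ has Gauss norm $1$. Its reduction $\bar p_j\in\C[u][y,z,w]$ is nonzero and vanishes at $u=0$. Let $e_j\geq1$ be its degree in $u$.

Give $y,z,w$ general complex values. By the theory of Newton polygons, $p$ then has exactly $e_j$ zeros in the disc $|t-t_j|\leq|\alpha_j|$, counted with multiplicity. These $i$ discs are disjoint, so $\sum e_j\leq d$. Fix $j$ with $e_j\leq d/i$. Put $C=S\cap H_j$ and
\[ f(u)=F_K\big((t_j+\alpha_ju)y,y,z,w\big).\]
The coefficients of $f$ are integral, and its reduction is
\[ \bar f(u)=F|_{H_j}+y^i\,\bar p_j(u).\]
This is a non-constant family of plane curves, of degree $e_j$ in $u$, whose fiber at $u=0$ is $C$.

\emph{Step 3: the line bundles survive.} Let $\str$ be the ring of integers of the finite extension of $\C((s))$ generated by $\alpha_j$. Let $\mathcal U\subset\Spec\str[u]$ be the open set over which $f=0$ is smooth, and let $\mathcal C\ra\mathcal U$ be this family of curves. The set $\mathcal U$ contains the section $u=0$, over which the family is $C\times\Spec\str$.

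The generic fiber of $\mathcal C\ra\Spec\str$ maps to the surface $F_K=0$. Pull back the $r$ line bundles and extend them to the regular scheme $\mathcal C$. On $C\times\Spec\str$ the extensions agree generically with the constant bundles $L_1|_C,\dots,L_r|_C$. Since the Picard scheme of $C$ is separated, they agree with them on the special fiber too.

Thus the family $\bar f=0$ carries $r$ line bundles near $u=0$ that specialize to $L_1|_C,\dots,L_r|_C$. These are independent by Lemma~\ref{flag}(1). Hence the curve $\bar f=0$ over $\C(u)$ has a Picard group of rank at least $r$.

\emph{Step 4: there is no constant part.} Suppose that the Jacobian of $\bar f=0$ has a nonzero constant part. Specializing to $u=0$ and using Lemma~\ref{flag}(2), we see that the whole Jacobian is isogenous to a constant abelian variety. By Torelli's theorem the smooth curves $\bar f(u)=0$ are all isomorphic. Since $d\geq4$, they are projectively equivalent. So, for $u$ near $0$, the form $\bar f(u)$ lies in the $\GL_3$-orbit of $F|_{H_j}$. This orbit is smooth, so the first nonzero Taylor coefficient of $\bar f(u)-\bar f(0)$ is tangent to it. That coefficient is divisible by $y^i$, which contradicts Lemma~\ref{flag}(3).

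Lemma~\ref{MW} now gives $r<3e_j(d-1)^2\leq3d(d-1)^2/i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainLarge}] We may assume that $\NL_r\neq\emptyset$. Then $r$ is at most the second Betti number $d^3-4d^2+6d-2$, which is at most $d(d-1)^2$. The integer $i=\lceil3d(d-1)^2/r\rceil$ therefore satisfies $3\leq i\leq4d(d-1)^2/r$. Proposition~\ref{break} gives
\[ \dim\NL_r\leq iN_d\leq\frac{4d^2(d-1)^2(d+1)(d+2)}{(d-3)\,r}\leq\frac{4(d+1)}{d-3}\cdot\frac{d^5}{r}\leq\frac{20\,d^5}{r}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{threshold} and~\ref{KloCor}] Corollary~\ref{threshold} follows from the two theorems and the inclusions $\NL_{r+1}\subset\NL_r$.

For Corollary~\ref{KloCor}, let $d$ be large and put $r_0=\lfloor10^{-7}d^2\rfloor$. For $2\leq r\leq d-2$ we use $\codim\NL_2=d-3$. For $d-2<r\leq r_0$, Theorem~\ref{MainSmall} and (\ref{cbasic}) give $\codim\NL_r\geq rd/5$. The case $r=r_0$ then covers all $r$ with $r_0\leq r\leq r_0d/5$. For the remaining $r$, Theorem~\ref{MainLarge} reduces the claim to $r+20d^5/r\leq d^3/6$. The left side is convex in $r$, and the inequality holds at both $r=r_0d/5$ and $r=d^3/6-121d^2$.
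\end{proof}

\section{Concluding remarks}\label{concl}

\begin{Rem} We have not tried to optimize the constant $10^{-7}$. By Proposition~\ref{grid}, for every $x\in(0,1)$ we have
\[ \dim\NL_{\lfloor xd^2\rfloor}\geq\tfrac16(1-x)^3d^3-O(d^2).\]
We expect the leading term to be correct for all $x\leq1/2$, but we can prove this only for small $x$. The method of Section~\ref{support} requires the degree of $g$ to be a small fraction of $d$.
\end{Rem}

\begin{Rem} Beyond $x=1/2$ the problem changes its nature. Let $e$ divide $d$, let $f(x,y,z)$ define a smooth plane curve of degree $d$, and let $\Sigma$ be the cyclic cover $v^e=f$ of the plane. For general $G\in A_{d/e}$ the surface $G^e=f$ is smooth and finite over $\Sigma$. Hence
\[ \dim\NL_{\rho(\Sigma)}\geq a_{d/e}>\frac{d^3}{6e^3}.\]
For fixed $e$ we have $h^{1,1}(\Sigma)\sim\frac{(e-1)(4e+1)}{6e}\,d^2$.

Take $e=2$, so that $h^{1,1}(\Sigma)\sim 3d^2/4$. If the leading term in the previous remark were correct for some $x\in(1/2,3/4)$, then every smooth double plane of large degree would have Picard number below $xd^2$. In the same way, a bound $\dim\NL_{\lfloor Cd^2\rfloor}=o(d^3)$ for one constant $C$ would give $\rho(\Sigma)<Cd^2$ for every fixed $e$ and all large $d$. Both statements would improve the Hodge bound by a constant factor for individual surfaces, including rigid ones. We do not know how to prove either of them.
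\end{Rem}

\begin{thebibliography}{99}

\bibitem{Dan} A. Dan, \emph{On a conjecture due to Griffiths and Harris}, arXiv:1404.5717.

\bibitem{DelH} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DelW} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Green} M. L. Green, \emph{Components of maximal dimension in the Noether-Lefschetz locus}, J. Differential Geom. \textbf{29} (1989), 295--302.

\bibitem{Grif} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. \textbf{90} (1969), 460--541.

\bibitem{GH} P. Griffiths and J. Harris, \emph{Infinitesimal variations of Hodge structure II: an infinitesimal invariant of Hodge classes}, Compositio Math. \textbf{50} (1983), 207--265.

\bibitem{GP} L. Gruson and C. Peskine, \emph{Genre des courbes de l'espace projectif}, in: Algebraic Geometry (Troms\o, 1977), Lecture Notes in Math. 687, Springer, 1978, 31--59.

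\bibitem{Har} R. Hartshorne, \emph{Generalized divisors on Gorenstein curves and a theorem of Noether}, J. Math. Kyoto Univ. \textbf{26} (1986), 375--386.

\bibitem{JLR} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in Bend-and-Break}, arXiv:2509.08065.

\bibitem{Klo} R. Kloosterman, \emph{Higher Noether-Lefschetz loci of elliptic surfaces}, J. Differential Geom. \textbf{76} (2007), 293--316.

\bibitem{Lop} A. F. Lopez, \emph{Noether-Lefschetz theory and the Picard group of projective surfaces}, Mem. Amer. Math. Soc. \textbf{89} (1991), no. 438.

\bibitem{Mac} C. Maclean, \emph{A second-order invariant of the Noether-Lefschetz locus and two applications}, Asian J. Math. \textbf{9} (2005), 373--399.

\bibitem{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem{Otw} A. Otwinowska, \emph{Composantes de petite codimension du lieu de Noether-Lefschetz: un argument asymptotique en faveur de la conjecture de Hodge pour les hypersurfaces}, J. Algebraic Geom. \textbf{12} (2003), 307--320.

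\bibitem{Ray} M. Raynaud, \emph{Caract\'eristique d'Euler-Poincar\'e d'un faisceau et cohomologie des vari\'et\'es ab\'eliennes}, S\'eminaire Bourbaki 1964/65, Exp. 286.

\bibitem{Voi} C. Voisin, \emph{Une pr\'ecision concernant le th\'eor\`eme de Noether}, Math. Ann. \textbf{280} (1988), 605--611.

\end{thebibliography}

\end{document}
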